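# Scattering for the energy-critical wave equation on asymptotically flat spacetimes, without smallness or light-cone conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence, scattering, and a spacetime bound in terms of the energy for the defocusing quintic wave equation on two classes of long-range backgrounds on $\mathbb R^{1+3}$. The first consists of small time-dependent perturbations of Minkowski space, with no extra decay near the light cone. The second consists of stationary non-trapping metrics of arbitrary size whose light rays do not refocus. It contains every real-analytic, and a generic smooth, stationary non-trapping metric. The main step is a rigidity theorem valid in every stationary non-trapping geometry. With a theorem of Lafontaine and Laurent, it also gives scattering outside every non-trapping obstacle that satisfies their non-reconcentration condition.

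## 1. Introduction

We study real solutions of
$$Pu=ku^5,\qquad P=\partial_\alpha g^{\alpha\beta}\partial_\beta,\qquad u[0]\in\mathcal H=\dot H^1(\mathbb R^3)\times L^2(\mathbb R^3),\tag{1.1}$$
where $u[t]=(u(t),\partial_tu(t))$. The symmetric matrix $g$ and the function $k>0$ are smooth. The equation $\Box_{\mathbf g}u=u^5$ has this form, with $g^{\alpha\beta}=\sqrt{|\mathbf g|}\,\mathbf g^{\alpha\beta}$ and $k=\sqrt{|\mathbf g|}$.

Write $m=\operatorname{diag}(-1,1,1,1)$, $h=(g-m,k-1)$, $r=|x|$ and $\partial=(\partial_t,\nabla)$. Fix $\gamma\in(0,\frac12]$. Decreasing $\gamma$ only weakens the decay assumptions below.

A *solution* on an interval $I$ satisfies $u[\cdot]\in C(I;\mathcal H)$ and $u\in L^5_{\rm loc}(I;L^{10})$. A global solution *scatters* if there are solutions $v_\pm$ of $Pv_\pm=0$ with $\|u[t]-v_\pm[t]\|_{\mathcal H}\to0$ as $t\to\pm\infty$.

### 1.1. Previous results

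On Minkowski space, all solutions are global and scatter, with spacetime bounds in terms of the energy [ShS, BS, BG, Tao]. For variable coefficients, global existence was studied in [IM, ZL].

Looi and Tohaneanu [LT] proved scattering when, for a small $\varepsilon$,
$$|\partial^Jh|\le\varepsilon\langle x\rangle^{-|J|-\gamma},\qquad |J|\le2,\tag{1.2}$$
and in addition, with $\underline L=\partial_r-\partial_t$,
$$|h|\lesssim\varepsilon\frac{\langle t-r\rangle^{1/2}}{\langle x\rangle^{\gamma}\langle t+r\rangle^{1/2}},\qquad |h^{\underline L\underline L}|\lesssim\varepsilon\frac{\langle t-r\rangle}{\langle x\rangle^{\gamma}\langle t+r\rangle}.\tag{1.3}$$
For time-independent $h$, (1.3) forces $h^{\underline L\underline L}=O(r^{-1-\gamma})$, which excludes even a Schwarzschild tail. Their theorem gives no uniform spacetime bound. Dodson and Looi [DL] later obtained an explicit $L^8_{t,x}$ bound, again for small perturbations, in terms of higher Sobolev norms of the data.

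Outside an obstacle, scattering is known for star-shaped obstacles [BSS], for generalisations of these, and for certain pairs of convex obstacles [LL]. Lafontaine and Laurent [LL] state the conjecture that it holds outside every non-trapping obstacle. Under a non-reconcentration condition, they reduce the conjecture to the nonexistence of nonzero solutions with precompact trajectory, which they leave open.

All these proofs need a Morawetz-type multiplier adapted to the whole geometry. The non-trapping condition does not supply one.

### 1.2. New results

Call the coefficients *stationary* if they are independent of $t$, $g^{00}<0$, $(g^{ij})$ is positive definite, and
$$|\partial^Jh|\le C_J\langle x\rangle^{-|J|-\gamma}\quad\text{for all }J.\tag{1.4}$$
The constants $C_J$ may be large. Define $p(x,\xi)>0$ by requiring the covector $(-p,\xi)$ to be null. Let $\mathsf x(t;x,\xi)$ be the position component of the Hamiltonian flow of $p$, so that $t\mapsto(t,\mathsf x(t;x,\xi))$ are the null geodesics through $(0,x)$. We call $g$

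- *non-trapping* if $|\mathsf x(t;x,\xi)|\to\infty$ as $|t|\to\infty$, for all $x$ and all $\xi\neq0$;
- *non-refocusing* if $\Sigma(t,x,y)=\{\xi\in\mathbb S^2:\mathsf x(t;x,\xi)=y\}$ has measure zero for all $x,y$ and all $t\ne0$.

**Theorem 1.** *Assume one of the following.*

**(A)** *The coefficients, which may depend on time, satisfy (1.2) with $\varepsilon\le\varepsilon_0(\gamma)$.*

**(B)** *The coefficients are stationary, non-trapping and non-refocusing.*

*Then every $u[0]\in\mathcal H$ gives a unique global solution of (1.1), and this solution scatters. There is a finite nondecreasing function $M$, depending only on the coefficients, such that*
$$\|u\|_{L^5(\mathbb R;L^{10})}+\|u\|_{L^8(\mathbb R^{1+3})}\le M(\|u[0]\|_{\mathcal H}).$$

Part (A) contains the theorem of [LT]. It removes both conditions in (1.3) and adds a bound that involves only the energy norm of the data. Part (B) removes smallness. Its non-refocusing hypothesis is mild:

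**Proposition 2.** *Every real-analytic stationary $g$ is non-refocusing. The non-refocusing metrics form a dense $G_\delta$ subset of the stationary ones, in the topology of the seminorms in (1.4).*

Non-trapping is an open condition. So Theorem 1 covers all real-analytic, and generic smooth, stationary non-trapping metrics.

The main step towards (B) needs no hypothesis on refocusing. By a *non-trapping exterior domain* we mean a connected open $\Omega\subset\mathbb R^3$ with compact complement and smooth boundary, having no infinite-order contact with lines, in which every generalised geodesic leaves every compact set.

**Theorem 3 (rigidity).** *Consider either (1.1) with stationary non-trapping coefficients, or $\Box u=u^5$ with Dirichlet conditions in a non-trapping exterior domain. A global solution whose trajectory $\{u[t]:t\in\mathbb R\}$ is precompact in the energy space is zero.*

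**Corollary 4.** *Let $\Omega$ be a non-trapping exterior domain. Suppose that for all $x,y\in\overline\Omega$ and $t>0$, the directions of the generalised geodesics from $x$ that reach $y$ at time $t$ form a null set. Then every finite-energy Dirichlet solution of $\Box u=u^5$ in $\Omega$ scatters, and its $L^5L^{10}$ norm is bounded in terms of its energy.*

*Proof.* Theorem 1.6 of [LL] gives this conclusion under four hypotheses. The first is the non-reconcentration condition just stated. The next two, weak trapping and global Strichartz estimates, hold in every non-trapping exterior domain, as noted there. The last is that no nonzero solution has a precompact trajectory, which is Theorem 3. ∎

We do not remove the non-refocusing hypothesis from (B) or from Corollary 4, and $M$ is not explicit.

### 1.3. Method

Sections 3 and 4 use Bourgain's induction on energy [Bo], in a compactness form as in [KM]. The role of refocusing goes back to [G1, I], and our condition is the analogue of the one in [LL].

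The new idea is in Section 5. We put an invariant probability measure on the closure of a precompact trajectory. Then $-i\partial_t$ becomes a self-adjoint operator, and $\partial_tu$ solves a Hilbert-space-valued Helmholtz equation with no zero-frequency component. A Carleman estimate at infinity, uniform in the frequency, shows that $\partial_tu=0$ outside a ball, almost surely.

Such Carleman estimates come from the theory of embedded eigenvalues [KT, MST]. The weights in Lemma 5.1 are related to those of [DR]. Regularity and time-analyticity on compact invariant sets, followed by unique continuation, is an idea from [HR, JL, LLo].

## 2. Preliminaries

Let $\nabla_\perp$ be the angular part of $\nabla$. Put $S(I)=L^5(I;L^{10})$, $N(I)=L^1(I;L^2)$, and
$$\|u\|_{Z(I)}=\|\partial u\|_{L^\infty L^2}+\|u\|_{L^4L^{12}}+\sup_{R\ge1}R^{-1/2}\|\partial u\|_{L^2(I\times\{r\le R\})}.$$
By Hölder's inequality,
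$$\|u\|_S^5\le\|u\|_{L^\infty L^6}\|u\|^4_{L^4L^{12}}\lesssim\|u\|_Z^5.\tag{2.1}$$

**The linear estimate.** In case (A), and for stationary non-trapping coefficients,
$$\|u\|_{Z(I)}\lesssim\|u[t_0]\|_{\mathcal H}+\|Pu\|_{N(I)},\qquad t_0\in I,\tag{2.2}$$
uniformly in $I$. In case (A) this is [MT, Theorems 4 and 6, Remark 8], and the constant depends only on $\gamma$.

In the stationary case, $\partial_ig^{ij}\partial_j$ is coercive on $\dot H^1$ and the energy is conserved. So [MST, Theorem 2.15] bounds the local energy norms of $\partial u$ and $\langle x\rangle^{-1}u$. The $L^4L^{12}$ bound follows by the usual gluing. By Duhamel's formula assume $Pu=0$, and let $\chi\in C_c^\infty$ equal $1$ on a large ball. Then $(1-\chi)u$ solves an equation whose coefficients are a small perturbation of $m$. Its source is compactly supported in $x$ and controlled in $L^2_{t,x}$, so [MT, Theorem 6] applies. For $\chi u$, apply local Strichartz estimates on unit time intervals and sum using the local energy bound.

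**Local theory.** The first three facts below are standard consequences of (2.1) and (2.2).

**(L1)** The problem is locally well posed, with finite speed of propagation. A solution with finite $S$ norm up to a finite endpoint extends past it. At an infinite endpoint it scatters. Small data give global solutions with $\|u\|_Z\lesssim\|u[0]\|_{\mathcal H}$.

**(L2)** Suppose $\|\tilde u\|_{S(I)}\le A$, and $\eta=\|\varphi-\tilde u[t_0]\|_{\mathcal H}+\|P\tilde u-k\tilde u^5\|_{N(I)}$ is small in terms of $A$. Then the solution with $u[t_0]=\varphi$ exists on $I$, and $\|u-\tilde u\|_{Z(I)}\le C(A)\eta$.

**(L3)** For each $A$ there is $\eta>0$ such that a solution with $\|\partial u\|_{L^\infty L^2}\le A$ and $\|u\|_{L^\infty L^6}\le\eta$ has $\|u\|_S\le C(A)$.

**(L4)** For constant coefficients with $g^{00}<0$, $(g^{ij})>0$ and $k>0$, every solution is global and lies in $S(\mathbb R)$. This is the Minkowski theorem [ShS, BS, BG], because a substitution $x\mapsto B(x-tv)$ turns $g$ into a multiple of $m$.

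**A multiplier identity.** Let $Pu=\kappa ku^5+f$ with $\kappa\in\{0,1\}$, and put $\mathcal L=\frac12g^{\alpha\beta}\partial_\alpha u\partial_\beta u+\frac\kappa6ku^6$. For a vector field $X$ and a function $q$, let
$$J^\alpha=X^\alpha\mathcal L-g^{\alpha\beta}\partial_\beta u\,(Xu+qu).$$
Differentiating gives
$$\begin{aligned}\partial_\alpha J^\alpha={}&(\operatorname{div}X)\mathcal L-g^{\alpha\beta}\partial_\alpha X^\mu\partial_\beta u\partial_\mu u+\tfrac12(Xg^{\alpha\beta})\partial_\alpha u\partial_\beta u+\tfrac\kappa6(Xk)u^6\\&-q\,(g^{\alpha\beta}\partial_\alpha u\partial_\beta u+\kappa ku^6)-u\,g^{\alpha\beta}\partial_\alpha q\,\partial_\beta u-f(Xu+qu).\end{aligned}\tag{2.3}$$
Its integrated forms extend to finite-energy solutions by smoothing the data and $Pu$.

The choice $X=\partial_t$, $q=0$ gives the usual local energy inequality on truncated cones, and the energy
$$E(u,t)=\int\tfrac12\big(-g^{00}u_t^2+g^{ij}\partial_iu\partial_ju\big)+\tfrac k6u^6\,dx.$$
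It is conserved in the stationary case. For case (A), put
$$\Lambda_I(u)=\int_I\!\int\langle x\rangle^{-1-\gamma}(|\partial u|^2+u^6)\,dx\,dt.$$
Since $\int r^{-1}u^6\le\|u/r\|_2\|u\|_{10}^5$, we have $\Lambda_I(u)\lesssim\|u\|_{Z(I)}^2+\|u\|_{Z(I)}^6$. In case (A), solutions satisfy, for $t,t_0\in I$,
$$|E(u,t)-E(u,t_0)|\le C_\gamma\varepsilon\Lambda_I(u),\qquad E(u,t)+\Lambda_I(u)\le C_\gamma E(u,t_0).\tag{2.4}$$
The first bound follows from (2.3). The second is [LT, Theorem 4.1], which does not use (1.3). It is stated there for $k=1$. By (2.3), a general $k$ adds terms $O(\varepsilon\langle x\rangle^{-1}u^6)$, which are absorbed by the positive term $\langle x\rangle^{-1}u^6$ in that proof.

## 3. The evolution of a bubble

A *frame* is a sequence $(t_n,x_n,\lambda_n)$ with $\lambda_n>0$. Put
$$\Gamma_nV(t,x)=\lambda_n^{-1/2}V\Big(\frac{t-t_n}{\lambda_n},\frac{x-x_n}{\lambda_n}\Big),$$
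and write $\Gamma_n$ also for the corresponding isometry of $\mathcal H$. After passing to a subsequence, a frame is of one of three types:

- *far*: $|x_n|+\lambda_n\to\infty$;
- *small*: $x_n$ converges and $\lambda_n\to0$;
- *fixed*: $x_n$ converges and $\lambda_n\to\lambda\in(0,\infty)$.

Let $G_n(s,y)=(g,k)(t_n+\lambda_ns,x_n+\lambda_ny)$. For far and small frames we pass to a further subsequence so that, for some constant $G_\infty=(g_\infty,k_\infty)$,
$$G_n\to G_\infty,\quad\partial G_n\to0\qquad\text{in }L^2_{\rm loc}(dy),\text{ locally uniformly in }s.\tag{3.1}$$
For small frames this follows from $|\partial G_n|\lesssim\lambda_n$. For far frames $G_\infty=(m,1)$, and we use $|\partial G_n|\lesssim|y+x_n/\lambda_n|^{-1}\langle x_n+\lambda_ny\rangle^{-\gamma}$.

Given intervals $I_n\ni t_n$, call the frame *dispersing* if it is far, or it is small and (B) holds, or it is small and $|I_n|\to0$.

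**Lemma 3.1.** *Let $\partial_\alpha g_n^{\alpha\beta}\partial_\beta z_n=0$ on $[0,1]\times\mathbb R^3$. Assume the $g_n$ are smooth and uniformly bounded, $-g_n^{00}$ and $(g_n^{ij})$ are uniformly positive, and $g_n\to m$ locally uniformly on $[0,1]\times(\mathbb R^3\setminus0)$. Assume $\partial z_n$ is bounded in $L^\infty L^2$ and $z_n[0]$ is supported in $\{r\le o(1)\}$. Put*
$$\beta=\limsup_n\int_0^1\!\!\int|(t\partial_t+x\cdot\nabla)g_n|\,|\partial z_n|^2\,dx\,dt.$$
*Then $\|z_n(1)\|_2\to0$, and*
$$\limsup_n\big(\|\nabla_\perp z_n(1)\|_2^2+\|\partial z_n(1)\|^2_{L^2(r\le1/2)}\big)\lesssim\beta,$$
*with a constant depending only on the uniform bounds for $g_n$. If $\beta=0$, then $\|z_n(1)\|_6\to0$.*

*Proof.* The speed of propagation is bounded, so at time $\eta$ the support lies in $\{r\le C\eta\}$ for large $n$. On compact subsets of $\{r\ge\eta\}$ the speed is at most $1+o(1)$. Since $\eta>0$ is arbitrary, $z_n[1]$ is supported in $\{r\le1+o(1)\}$.

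The sequence $z_n$ is precompact in $C([0,1];L^2)$. By the weak formulation, any limit solves $\Box z=0$ with zero data. Hence $\|z_n(1)\|_2\to0$.

Use (2.3) with $X=t\partial_t+x\cdot\nabla$, $q=1$, $\kappa=0$. Its right side reduces to $\frac12(Xg_n^{\alpha\beta})\partial_\alpha z_n\partial_\beta z_n$. If $e_n$ is the linear energy density, then $J^0=te_n-g_n^{0\beta}\partial_\beta z_n(x\cdot\nabla z_n+z_n)$. The integral of $J^0$ at $t=0$ is $o(1)$, so
$$\int_{t=1}\big(e_n-g_n^{0\beta}\partial_\beta z_n\,x\cdot\nabla z_n\big)dx\lesssim\beta+o(1).$$
On a small fixed ball about $0$, the integrand is at least $c|\partial z_n|^2$. On the rest of the support it is at least
$$\tfrac12|\nabla_\perp z_n|^2+\tfrac12(1-r)\big(|\partial_tz_n|^2+|\partial_rz_n|^2\big)-o(1)|\partial z_n|^2.$$
This proves the inequality.

Suppose $\beta=0$. Sobolev's inequality gives $z_n(1)\to0$ in $L^6(r\le\frac12)$. On $\frac14\le r\le2$, use a partition of unity and apply $\|f\|_6^3\lesssim\prod_{i=1}^3\|\partial_if\|_2$ in polar coordinate charts. Two factors tend to zero and the third is bounded. ∎

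**Lemma 3.2.** *Let the frame be dispersing, let $\varphi\in\mathcal H$, and let $Pv_n=0$ with $v_n[t_n]=\Gamma_n\varphi$. If $t_n+T_n\in I_n$ and $|T_n|/\lambda_n\to\infty$, then $\|v_n(t_n+T_n)\|_6\to0$.*

*Proof.* We may pass to subsequences and, reversing time if necessary, assume $T_n>0$. By (2.2) it suffices to treat a dense set of $\varphi$, so take $\varphi$ smooth and compactly supported. *Rescaling $v_n$ about $y$ by $T$* means forming $T^{1/2}v_n(t_n+Tt,y+Tx)$. There are four cases.

*Case 1: $T_n/\langle x_n\rangle\to0$.* Rescale about $x_n$ by $T_n$. Only a fixed compact set matters, and there the coefficients converge in $C^1$ to a constant. After the substitution in (L4), Lemma 3.1 applies with $\beta=0$.

*Case 2: $T_n/\langle x_n\rangle\to\infty$.* Let $\mathcal T$ be the set of all sequences $T_n'$ with $T'_n/(\langle x_n\rangle+\lambda_n)\to\infty$. For any of them, Lemma 3.1 applies after rescaling about $0$ by $T_n'$. By (2.2), the contribution of $x\cdot\nabla g$ to $\beta$ is at most a constant times
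$$\limsup_n\frac1{T_n'}\int_{t_n}^{t_n+T'_n}\!\!\int\langle x\rangle^{-\gamma}|\partial v_n|^2\lesssim\limsup_n\Big(R^{-\gamma}+\frac R{T_n'}\Big)$$
for every $R\geq1$. So it vanishes, and $\beta=0$ in case (B).

In case (A), put
$$\ell_n(T)=\int_{t_n+T}^{t_n+1.1T}\!\!\int\langle x\rangle^{-1-\gamma}|\partial v_n|^2,\qquad a=\sup_{(T_n')\in\mathcal T}\limsup_n\ell_n(T_n').$$
The $\ell_n$ are uniformly bounded, so the contribution of $\partial_tg$ gives
$$\beta\lesssim\varepsilon\limsup_n\sum_{j\ge1}1.1^{-j}\ell_n(1.1^{-j}T_n')\lesssim\varepsilon a.$$
Cut off $v_n[t_n+T_n']$ to $r\le T_n'/2$, leaving it unchanged on $r\le0.45\,T_n'$. By Lemma 3.1, the result has squared norm at most $C\varepsilon a+o(1)$. The speed of propagation is at most $2$, so its linear evolution equals $v_n$ on $r\le T_n'/4$ for a time $0.1\,T_n'$. The region $r\ge T_n'/4$ contributes $O(T_n'^{-\gamma})$ to $\ell_n(T_n')$. Thus (2.2) gives $a\le C_\gamma\varepsilon a$. For small $\varepsilon_0$ we get $a=0$, and so $\beta=0$.

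*Case 3: $T_n\approx d_n:=|x_n|\to\infty$.* We show that the wave misses the region where $h$ matters. Rotate so that $x_n/d_n\to(0,0,1)$. By density take $\varphi=\partial_1\zeta$, with $\zeta$ smooth and compactly supported. Put
$$R_n=\lambda_n+d_n^{1/(1+\gamma/2)},\qquad\text{so that}\qquad R_n/d_n\to0,\quad d_nR_n^{-1-\gamma}\to0.$$
Cut off $g-m$ to get $\tilde g_n$, equal to $m$ on $r\le R_n/2$ and to $g$ on $r\ge R_n$. Then $|\partial^J(\tilde g_n-m)|\lesssim(R_n+r)^{-|J|-\gamma}$ for $|J|\le2$.

Let $\tilde P_n$ be the corresponding operator, and solve $\tilde P_nw_n=0$, $w_n[t_n]=\Gamma_n\zeta$. Apply the energy inequality to $w_n$ and $\lambda_n\nabla w_n$, using the equation to express $\partial_t^2w_n$. Since $\lambda_n\le R_n$, Gronwall's inequality gives
$$\|\partial w_n(t)\|_2+\lambda_n\|\partial^2w_n(t)\|_2\lesssim1,\qquad t_n\le t\le t_n+T_n.$$

Choose logarithmic cutoffs $\chi_n$, equal to $0$ on $r\le2R_n$ and to $1$ on $r\ge d_n/2$, with $r|\nabla\chi_n|+r^2|\nabla^2\chi_n|\to0$ uniformly. Put
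$$y_n=\frac{\lambda_n}{d_n}\chi_n\,(x^3\partial_1-x^1\partial_3)w_n.$$
Then $y_n[t_n]-\Gamma_n\varphi\to0$ in $\mathcal H$. Rotations commute with $\Box$, so
$$|Py_n|=|\tilde P_ny_n|\le o(1)\frac{\lambda_n}{d_n}\big(|\partial^2w_n|+R_n^{-1}|\partial w_n|\big).$$
This tends to zero in $N([t_n,t_n+T_n])$. So on this interval, both $v_n$ and the solution $\tilde v_n$ of $\tilde P_n\tilde v_n=0$ with data $\Gamma_n\varphi$ equal $y_n+o(1)$ in energy. Rescale $\tilde v_n$ about $x_n$ by $T_n$. Since $T_n\|\partial\tilde g_n\|_\infty\to0$, Lemma 3.1 applies with $\beta=0$.

*Case 4: $T_n\to T\in(0,\infty)$ and $x_n\to x_\infty$.* The frame is small and $|I_n|\not\to0$, so (B) holds and we may take $t_n=0$.

Fix $y\in\mathbb R^3$ and $\eta>0$. The closed cone $\Sigma=\mathbb R\,\Sigma(T,x_\infty,y)\cup\{0\}$ is a null set. Choose $\varphi'$ with $\|\varphi-\varphi'\|_{\mathcal H}\le\eta$ and $\widehat{\varphi'}\in C_c^\infty(\mathbb R^3\setminus\Sigma)$. Choose a symbol $a(\xi)$ of order $0$ that vanishes on a conic neighbourhood of $\Sigma\setminus0$ and satisfies $a(D)\Gamma_n\varphi'=\Gamma_n\varphi'$ for large $n$.

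Let $\chi=1$ near $x_\infty$, with sufficiently small support. Then there is a neighbourhood $O$ of $(T,y)$ met by no null bicharacteristic that starts at $t=0$ over $\operatorname{supp}\chi\times\operatorname{supp}a$. By propagation of singularities, for every $\varphi''\in\mathcal H$ the linear solution with data $\chi a(D)\varphi''$ is smooth in $O$. By the closed graph theorem, the resulting map $\mathcal H\to C^\infty(O)$ is continuous. So it is compact into $C^1$ of any compact subset of $O$.

Now $\Gamma_n\varphi'\rightharpoonup0$ and $(1-\chi)\Gamma_n\varphi'\to0$. Hence $y$ has a neighbourhood $O_y$ with
$$\limsup_n\|\nabla v_n(T_n)\|_{L^2(O_y)}\lesssim\eta.$$
The functions $v_n(T_n)$ are supported in a fixed ball and tend weakly to zero, so they tend to zero in $L^2$. Cover the ball by finitely many grid cubes $Q$, each contained in some $O_y$. Sobolev's inequality on each cube gives
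$$\|v_n(T_n)\|_6^6\lesssim\sum_Q\|\nabla v_n(T_n)\|_{L^2(Q)}^6+o(1)\lesssim\eta^4+o(1).$$
Let $\eta\to0$. ∎

**Proposition 3.3.** *Let the frame be dispersing. Let $U\in S(\mathbb R)$ solve (1.1) with the constant coefficients $G_\infty$ and data $\varphi$. For large $n$, the solution $v_n$ of (1.1) with $v_n[t_n]=\Gamma_n\varphi$ exists on $I_n$, and $\|v_n-\Gamma_nU\|_{S(I_n)}\to0$.*

*Proof.* Let $P_\infty$ be the operator with coefficients $g_\infty$. Given $F\in N(\mathbb R)$, solve
$$P_\infty V=F,\quad V[0]=\varphi,\qquad\qquad Py_n=\lambda_n^{-2}\Gamma_nF,\quad y_n[t_n]=\Gamma_n\varphi.$$
We claim that $\|y_n-\Gamma_nV\|_{S(I_n)}\to0$.

By (2.2) we may take $\varphi$ and $F$ smooth and compactly supported, with $F=0$ for $|s|\ge A_0$. For fixed $A$, (3.1) gives $P(y_n-\Gamma_nV)\to0$ in $N(\{|t-t_n|\le A\lambda_n\})$. So $y_n-\Gamma_nV\to0$ in $Z$ on that interval.

Beyond the times $t_n\pm A_0\lambda_n$, the function $y_n$ is therefore within $o(1)$ of the free solutions with data $\Gamma_n(V[\pm A_0])$ at those times. Lemma 3.2 for the shifted frames, and a diagonal argument, give
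$$\lim_{A\to\infty}\limsup_n\sup\{\|y_n(t)\|_6:t\in I_n,\ |t-t_n|\ge A\lambda_n\}=0.$$
By (2.1) the same holds for the $S$ norm on this set. Also $\|V\|_{S(|s|\ge A)}\to0$. This proves the claim.

Take $F=k_\infty U^5$, so that $V=U$. The claim and (3.1) give $\|Py_n-ky_n^5\|_{N(I_n)}\to0$. Apply (L2). ∎

## 4. Induction on energy

Let $\mathcal M(E)$ be the supremum of $\|u\|_{S(I)}$ over solutions on compact intervals $I$ with $\sup_{t\in I}E(u,t)\le E$. Let $E_c=\sup\{E:\mathcal M(E)<\infty\}$, which is positive by (L1).

If $E_c=\infty$, Theorem 1 follows from (L1) and the energy bounds. The $L^8$ estimate comes from interpolating $S$ with $L^\infty L^6$.

So suppose $E_c<\infty$. Call a sequence of solutions $u_n$ on compact intervals $I_n$ *critical* if
$$\limsup_n\sup_{t\in I_n}E(u_n,t)\le E_c,\qquad\|u_n\|_{S(I_n)}\to\infty.$$
Critical sequences exist by the definition of $E_c$.

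**Lemma 4.1.** *Let $(u_n,I_n)$ be critical, and let $t_n\in I_n$ satisfy $\inf_n\|u_n(t_n)\|_6>0$. In case (A), $\Lambda_{I_n}(u_n)\not\to0$. In case (B), $u_n[t_n]$ has a subsequence that converges in $\mathcal H$.*

*Proof.* Suppose the conclusion fails. By the description of the lack of compactness in $\dot H^1\subset L^6$ [G2], there is a frame $(t_n,x_n,\lambda_n)$ such that, along a subsequence, $\Gamma_n^{-1}u_n[t_n]\rightharpoonup\varphi\ne0$. For a fixed frame we may take $x_n=0$ and $\lambda_n=1$.

Let $v_n$ and $w_n$ solve (1.1) with data $\Gamma_n\varphi$ and $u_n[t_n]-\Gamma_n\varphi$ at $t_n$. Along a subsequence, $G_n(0,\cdot)$ converges boundedly almost everywhere. Weak convergence and the Brezis–Lieb lemma then give
$$E(v_n,t_n)\to e>0,\qquad E(w_n,t_n)\le E_c-e+o(1).\tag{4.1}$$

*Step 1. The solution $v_n$ exists on $I_n$, and $\|v_n-\Gamma_nU\|_{S(I_n)}\to0$ for some $U\in S(\mathbb R)$.*

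For dispersing frames this is Proposition 3.3.

Suppose (B) holds and the frame is fixed. If $e=E_c$, then (4.1) gives strong convergence, contrary to our assumption. So $e<E_c$, and we take for $U$ the solution with data $\varphi$.

Suppose (A) holds and the frame is small or fixed. Then $u_n[t_n]$ has energy at least $c>0$ in a fixed ball. The local energy inequality gives $\Lambda_{I_n}(u_n)\gtrsim c\min(1,|I_n|)$, so $|I_n|\to0$. A small frame is therefore dispersing.

For a fixed frame take $U=0$. Indeed, the linear solution with data $\varphi$ at $t_n$ tends to zero in $S(I_n)$. For test functions $\varphi=(\varphi_0,\varphi_1)$ this follows by comparison with $\varphi_0+(t-t_n)\varphi_1$, and in general by density. Then apply (L2).

*Step 2. The two pieces do not interact.*

Let $J_n\ni t_n$ be the maximal subinterval of $I_n$ on which $w_n$ exists and has energy at most $E_c-e/2$. Then $\|w_n\|_{S(J_n)}\le\mathcal M(E_c-e/2)<\infty$. We claim that
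$$\|(v_n+w_n)^5-v_n^5-w_n^5\|_{N(J_n)}\to0.\tag{4.2}$$
This is clear if $U=0$. Otherwise let $W_n=\Gamma_n^{-1}(1_{J_n}w_n)$, and assume that the rescaled intervals converge.

The $W_n$ are bounded in energy and in $S$ on these intervals, and $W_n[0]\rightharpoonup0$. So a subsequence converges in $L^2_{\rm loc}(\mathbb R^{1+3})$. On the limiting interval, if it is not a point, the limit lies in $S$ and is a finite-energy weak solution of the limiting equation with zero data. By uniqueness the limit is zero.

Interpolating with the $S$ bound gives $W_n\to0$ in $L^4_tL^8_x$ on compact sets. Approximate $U$ in $S$ by bounded compactly supported functions. It follows that $U^4W_n$ and $UW_n^4$ tend to zero in $N$, which proves (4.2).

*Step 3. Conclusion.*

By (4.2) and (L2), $\|u_n-v_n-w_n\|_{Z(J_n)}\to0$. In case (B), $J_n=I_n$ by conservation of energy. In case (A), (2.4) gives
$$\Lambda_{J_n}(w_n)\lesssim\Lambda_{J_n}(u_n)+\Lambda_{J_n}(v_n)+o(1)\lesssim e+o(1),$$
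with constants depending only on $\gamma$. So on $J_n$ we have
$$E(w_n,t)\le E_c-e+C_\gamma\varepsilon e+o(1)\le E_c-\tfrac34e,$$
if $\varepsilon_0$ is small and $n$ is large. By (L1) and maximality, again $J_n=I_n$. In both cases $\|u_n\|_{S(I_n)}$ is bounded, a contradiction. ∎

**Proof of Theorem 1(A).** Take a critical sequence. By (2.4), $\Lambda_{I_n}(u_n)$ is bounded. Divide $I_n$ into $j_n$ intervals of equal $S$ norm, where $j_n\to\infty$ so slowly that these norms still tend to infinity. One of these intervals, $I_n'$, has $\Lambda_{I_n'}(u_n)\lesssim1/j_n$. By (L3), there are $t_n\in I_n'$ with $\|u_n(t_n)\|_6$ bounded below for large $n$. This contradicts Lemma 4.1. ∎

**Proof of Theorem 1(B), assuming Theorem 3.** Let $\eta$ be given by (L3) for energies up to $E_c+1$. Take a critical sequence, and times with $\|u_n(t_n)\|_6\ge\eta$. By Lemma 4.1 we may assume $u_n[t_n]\to\varphi$.

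The maximal solution $u$ with data $\varphi$ has energy in $(0,E_c]$, and $\|u(0)\|_6\ge\eta$. By (L2) its $S$ norm is infinite, say on its forward interval $[0,T_+)$.

We claim that the forward trajectory is precompact. Let $t_n'\to T_+$, and let $s_n$ be the last time in $[0,t'_n]$ with $\|u(s_n)\|_6\ge\eta$. The sequence $(u,[0,t_n'])$ is critical. So along a subsequence $u[s_n]\to\varphi'$ and $t'_n-s_n\to T\in[0,\infty]$. Let $u'$ be the solution with data $\varphi'$, with forward lifespan $T'$.

If $T\ge T'$, then $\|u'(t)\|_6\le\eta$ on $[0,T')$. By (L3) and (L1), $T'=\infty$ and $u'\in S([0,\infty))$. Then (L2) gives $u\in S([s_n,T_+))$ for large $n$, which is false. So $T<T'$ and $u[t'_n]\to u'[T]$. This proves the claim.

The local existence time is uniform on compact sets, so $T_+=\infty$. The $\omega$-limit set of $u$ is nonempty, compact and invariant, and its elements have positive energy. This contradicts Theorem 3. ∎

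## 5. Rigidity: proof of Theorem 3

Let $\Omega$ be $\mathbb R^3$ or the exterior domain. In the latter case $g=m$, $k=1$, $\mathcal H=\dot H^1_0\times L^2$, and all solutions satisfy the Dirichlet condition.

Non-trapping enters only through the estimates
$$\|\partial w\|_{L^\infty L^2}+\|w\|_{S(I)}+C_\rho^{-1}\|\partial w\|_{L^2(I\times\{r\le\rho\})}\lesssim\|w[t_0]\|_{\mathcal H}+\|Pw\|_{N(I)}.\tag{5.1}$$
On $\mathbb R^3$ they follow from (2.2). For exterior domains see [SmS, Bu, BLP, BSS]. Put $\delta=\gamma/2\le\frac14$. For large $\rho$ we use the exterior Hardy and Sobolev inequalities
$$\|w/r\|_{L^2(r>\rho)}+\|w\|_{L^6(r>\rho)}\lesssim\|\nabla w\|_{L^2(r>\rho)}.$$

### 5.1. Waves that do not radiate

Call $w$ *tight* if $\sup_{t\in\mathbb R}\|\partial w(t)\|_{L^2(r>\rho)}\to0$ as $\rho\to\infty$.

**Lemma 5.1.** *Let $w$ be a tight solution of $Pw=\kappa kw^5+f$ on $\mathbb R\times\Omega$, with $\kappa\in\{0,1\}$. Suppose that*
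$$\mathcal E=\sup_t\int(|\partial w|^2+\kappa w^6)\,dx,\qquad\mathcal F=\sup_s\|\langle x\rangle^{3/2}f\|_{N([s,s+1])}$$
*are finite. Then for $\rho\ge1$,*
$$\sup_t\int_{r>\rho}|\partial w|^2dx\lesssim B_\rho:=\rho^{-9/10}\mathcal E+\rho^{-1/2}\mathcal E^{1/2}\mathcal F.$$

*Proof.* Let $R_0$ be a large constant. It suffices to treat $t=0$ and $\rho\ge100R_0$. Put
$$\theta(t)=\rho+|t|/2,\qquad b(t,r)=(1-r^{-\delta})\min(1,r/\theta)^{19/10}\quad\text{for }r\ge R_0.$$
For $r\le R_0$, multiply this expression by a fixed cutoff that vanishes on $r\le R_0/2$. On $r\ge R_0$ we have
$$\delta r^{-\delta}b\le rb_r\le\tfrac{39}{20}b,\qquad|b_t|\le\tfrac12b_r.\tag{5.2}$$

Use (2.3) with $X=b\partial_r$ and $q=b/r$, and write $w'=w_r+w/r$. With the coefficients $(m,1)$ and $f=0$, the negative of the right side of (2.3) is
$$\tfrac12b_r(w_t^2+w'^2)-b_tw_tw'+\Big(\frac br-\frac{b_r}2\Big)|\nabla_\perp w|^2+\kappa\Big(\frac{2b}{3r}-\frac{b_r}6\Big)w^6-\frac{\partial_r(bw^2)}{2r^2}.$$
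The last term integrates to zero. By (5.2), on $r\ge R_0$ the sum of the others is at least a constant times
$$Q=b_r(w_t^2+w'^2)+\frac br\big(|\nabla_\perp w|^2+\kappa w^6\big).$$
The region $r\le R_0$ contributes $O_{R_0}(\theta^{-19/10}\mathcal E)$ at each time. On $r\geq R_0$, the perturbation $h$ contributes
$$O(br^{-1-\gamma})\,(|\partial w|^2+r^{-2}w^2+\kappa w^6).\tag{5.3}$$

We need a Hardy inequality. If $\nu(r)\ge0$ is bounded and $r^{-19/20}\nu$ is nonincreasing on $[R_0,\infty)$, then
$$\int_{r>R_0}\nu\frac{w^2}{r^2}dx\lesssim\int_{r>R_0}\nu w'^2dx+\nu(R_0)\mathcal E.\tag{5.4}$$
To prove it, put $W=rw$, so that $W_r=rw'$. Integrate $\int\nu r^{-2}W^2dr$ by parts, using $\int_r^\infty\nu(s)s^{-2}ds\le20\nu(r)/r$, and apply Cauchy–Schwarz. The boundary term is controlled by $R_0\int_{\mathbb S^2}w(R_0\sigma)^2d\sigma\lesssim\mathcal E$.

Take $\nu=br^{-1-\gamma}$. By (5.2) and (5.4), the spatial integral of (5.3) is at most
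$$CR_0^{-\delta}\int_{r>R_0}Q\,dx+C_{R_0}\theta^{-19/10}\mathcal E.$$
Fix $R_0$ so large that the first term can be absorbed.

Since $b\le(r/\theta)^{3/2}$, the source contributes $O(\theta^{-3/2}\|\langle x\rangle^{3/2}f\|_2\,\mathcal E^{1/2})$ at each time. The boundary terms $\int J^0dx$ tend to zero as $t\to\pm\infty$, because $w$ is tight, $b$ is bounded, and $b\to0$ locally uniformly. Integrating in time gives
$$\int_{\mathbb R}\int_{r>R_0}Q\,dx\,dt\lesssim B_\rho.$$

For $|t|\le\rho$ and $R_0\le r\le\rho$ we have $b_r\approx b/r\approx\rho^{-19/10}r^{9/10}$. Apply (5.4) with this last weight, truncated at $r=\rho$. We get
$$\frac1\rho\int_{|t|\le\rho}\int_{\rho/8\le r\le\rho}(|\partial w|^2+\kappa w^6)\,dx\,dt\lesssim B_\rho.$$
Now average the local energy inequality over $0\le t\le c\rho$, with $c$ small. Its source term is $O(\rho^{-1/2}\mathcal E^{1/2}\mathcal F)$. So the energy at $t=0$ in $\rho/4\le r\le\rho/2$ is $O(B_\rho)$. Sum over dyadic radii. ∎

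**Lemma 5.2.** *If $\kappa=0$ in Lemma 5.1, then $\mathcal E^{1/2}+\sup_s\|w\|_{S([s,s+1])}\lesssim\mathcal F$.*

*Proof.* For $T\ge1$ and $t\in[t_0,t_0+T]$ we have $\|\partial w(t_0)\|_2^2\lesssim\|\partial w(t)\|_2^2+T^2\mathcal F^2$. Average in $t$, using (5.1) on $r\le\rho$ and Lemma 5.1 on $r>\rho$. Taking the supremum over $t_0$ gives
$$\mathcal E\lesssim C_\rho^2T^{-1}(\mathcal E+T^2\mathcal F^2)+\rho^{-9/10}\mathcal E+\mathcal E^{1/2}\mathcal F+T^2\mathcal F^2.$$
Choose first $\rho$ and then $T$ large. This gives $\mathcal E\lesssim\mathcal F^2$, and the $S$ bound follows from (5.1). ∎

### 5.2. Regularity and decay

Let $\mathcal K\subset\mathcal H$ be the closure of the trajectory in Theorem 3. It is compact, and by the local theory the equation defines a continuous flow on it for all times.

**Lemma 5.3.** *Uniformly in $t$, in $\rho\geq1$, and over solutions $u$ with data in $\mathcal K$:*
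$$\text{(a) }\|\partial u(t)\|_{L^2(r>\rho)}\lesssim\rho^{-9/20},\qquad\text{(b) }\|\partial^2u\|_{L^\infty L^2}\lesssim1,\qquad\text{(c) }\|\langle x\rangle^{5/4}u(t)^4\|_3\lesssim1.$$

*Proof.* These solutions are tight, so (a) is Lemma 5.1 with $f=0$.

(b) By (a), the small data theory and finite speed of propagation, $\|u\|_{L^5([0,1];L^{10}(r>\rho))}\lesssim\rho^{-9/20}$. The restrictions of the solutions to $[0,1]$ form a compact subset of $S([0,1])$. Since $\frac38<\frac9{20}$, so do the functions $\langle x\rangle^{3/8}u$. Hence for each $\eta>0$ there is $C_\eta$ such that
$$\langle x\rangle^{3/8}|u|\le C_\eta+u_\eta,\qquad\sup_s\|u_\eta\|_{S([s,s+1])}\le\eta.$$

Let $w=u(\cdot+a)-u$, where the shift is in time. Then $w$ is tight, $\|w\|_{L^\infty L^2}\lesssim|a|$, and $|Pw|\lesssim(u^4+u(\cdot+a)^4)|w|$. Lemma 5.2 gives
$$\|\partial w\|_{L^\infty L^2}+\sup_s\|w\|_{S([s,s+1])}\lesssim C_\eta^4|a|+\eta^4\sup_s\|w\|_{S([s,s+1])}.$$
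Fix $\eta$ small, absorb the last term, divide by $|a|$ and let $a\to0$. This bounds $\partial u_t$ in $L^\infty L^2$, and $u_t$ in $S$ on unit intervals.

So $u$ is bounded in $W^{1,5}([s,s+1];L^{10})$, and therefore $u^5\in L^\infty L^2$. The equation now gives $\partial_ig^{ij}\partial_ju\in L^\infty L^2$. Elliptic regularity proves (b). By weak lower semicontinuity, the bound on $\nabla\partial u(t)$ holds at every time.

(c) Let $v$ be $u(t)$ cut off to $r>\rho$, and equal to $u(t)$ on $r>2\rho$. Since $\|v\|_\infty^2\lesssim\|\nabla v\|_2\|\nabla^2v\|_2$,
$$\|v^4\|_3\le\|v\|_6^2\|v\|_\infty^2\lesssim\|\nabla v\|_2^3\|\nabla^2v\|_2\lesssim\rho^{-27/20}.$$
Sum over large dyadic $\rho$, using $\frac{27}{20}>\frac54$. On bounded sets use (b). ∎

### 5.3. A Carleman estimate uniform in the frequency

**Lemma 5.4.** *There are $R$ and $C$, depending only on $g$, with the following property. Let $D$ be a bounded invertible self-adjoint operator on a complex Hilbert space $\mathfrak H$. Let $P_D$ be $P$ with $\partial_t$ replaced by $iD$. Let $w\in H^2_{\rm loc}(\mathbb R^3;\mathfrak H)$ vanish for $r\le R$ and satisfy $r^{1/8}(|w|+|\nabla w|)\in L^2$. Then for every $\tau\ge\frac14$, with $\Phi=\tau(\log r+r^{-\delta}/\delta)$,*
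$$\tau\int e^{2\Phi}r^{-1/4}\Big(|\nabla w|^2+\frac{\tau^2}{r^2}|w|^2\Big)dx\le C\int e^{2\Phi}r^2|P_Dw|^2dx.\tag{5.5}$$

The finiteness of the left side is part of the conclusion. Invertibility of $D$ is needed for this, but $C$ does not depend on $D$.

*Proof. Step 1: a truncated weight.* Put $s=\log r$, and take $R$ with $R^{-\delta}<\frac12$. Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. Define
$$\psi(s)=\tfrac18+\big(\tau(1-r^{-\delta})-\tfrac18\big)\zeta(s/n).$$
Let $\Phi_n$ be the primitive of $\psi$ in $s$ that equals $\Phi$ for $s\le n$. Then $\frac18\le\psi\le\tau$ and $\Phi_n\le\Phi$. For large $r$ we have $e^{\Phi_n}=c_nr^{1/8}$. Also
$$\eta_n:=\sup_{s\ge n}(|\psi'|+|\psi''|)\to0.$$
We take $n$ large in terms of $\tau$ and $D$, so that in particular $|\psi'|+|\psi''|\lesssim\psi$. Implicit constants below are independent of $\tau$, $D$, $n$ and $R$.

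*Step 2: conjugation.* Assume first that $w$ is smooth and compactly supported. Regard it as the spacetime function $e^{itD}w$, on which $P$ acts as $P_D$. Write $(\cdot,\cdot)=\operatorname{Re}\langle\cdot,\cdot\rangle_{\mathfrak H}$.

Every quadratic expression in this function and its derivatives is independent of $t$. So we may integrate by parts in all variables, including $t$, while integrating only over $(s,\sigma)\in\mathbb R\times\mathbb S^2$. Until Step 5, integrals and norms use the measure $ds\,d\sigma$, and divergences refer to $dt\,ds\,d\sigma$.

Measure tensors in the frame consisting of $r\partial_t$, $\partial_s$ and local orthonormal fields on $\mathbb S^2$. This frame has bounded structure functions. The contravariant tensor $A=r^2g$ satisfies
$$A=-r^2\partial_t\otimes\partial_t+\partial_s\otimes\partial_s+g_{\mathbb S^2}^{-1}+O(r^{-\gamma}),\qquad Y:=A\,ds=\partial_s+O(r^{-\gamma}).$$
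The error bounds also hold for derivatives along the frame.

We have $Pw=r^{-3}\operatorname{div}(rA\,dw)$. Put $v=e^{\Phi_n}r^{1/2}w$ and $X=\psi Y$. Then
$$e^{\Phi_n}r^{5/2}Pw=Lv:=L_+v+L_-v,$$
where
$$L_+v=\operatorname{div}(A\,dv)+(\psi^2A^{ss}-c)v,\qquad L_-v=-2Xv-(\operatorname{div}X)v,$$
and $c=r^{-1/2}\operatorname{div}(A\,dr^{1/2})=\frac14+O(r^{-\gamma})$.

*Step 3: two identities.* Put
$$Q=r^2|v_t|^2+|v_s|^2+|\nabla_\sigma v|^2+\psi^2|v|^2.$$
With $\mathcal L_X$ the Lie derivative, integration by parts gives
$$\int(L_+v,L_-v)=\int-(\mathcal L_XA)(dv,dv)+\big(A(d\operatorname{div}X,dv),v\big)+X(\psi^2A^{ss}-c)\,|v|^2.$$
Here
$$-\mathcal L_XA=2\psi'Y\otimes Y-\psi\mathcal L_YA,\qquad\mathcal L_YA=-2r^2\partial_t\otimes\partial_t+O(r^{-\gamma}),$$
and $d\operatorname{div}X=\psi''ds+O(\psi r^{-\gamma})$. Therefore
$$\int(L_+v,L_-v)=\int2\psi r^2|v_t|^2+\Big[2\psi'(|v_s|^2+\psi^2|v|^2)+\psi''(v_s,v)\Big]+O(\psi r^{-\gamma}Q).$$

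For $s\le n$ we have $|\psi''|=\delta\psi'\le2\psi\psi'$ and $\psi'\ge\delta r^{-\delta}\psi$. So the bracket is at least $\delta r^{-\delta}\psi^3|v|^2$ there. For $s\ge n$ it is $O(\eta_nQ)$. Put
$$\chi_n=\min(1,e^{s-n}),\qquad\nu=\psi\,(r^{-\delta}+\chi_n).$$
Expanding $\|Lv\|^2$ and using $\gamma=2\delta$, we obtain
$$\|L_+v\|^2+\int\psi r^2|v_t|^2+\int_{s\le n}r^{-\delta}\psi^3|v|^2\lesssim\|Lv\|^2+(R^{-\delta}+\eta_n)\int\nu Q.\tag{5.6}$$

The second identity is
$$-\int(L_+v,\nu v)=\int\nu A(dv,dv)+\nu'(Yv,v)-\nu(\psi^2A^{ss}-c)|v|^2.$$
For large $R$ we have $A(dv,dv)\ge\frac12(|v_s|^2+|\nabla_\sigma v|^2)-2r^2|v_t|^2$. Also $|\nu'|\lesssim\nu\le2\psi$. By Cauchy–Schwarz,
$$\int\nu Q\lesssim\|L_+v\|^2+\int\nu\big(r^2|v_t|^2+\psi^2|v|^2\big).\tag{5.7}$$

*Step 4: absorption.* Since $v_t=iDv$, for large $n$ we have
$$\chi_n\psi^2|v|^2\le e^{-n}r\tau^2\|D^{-1}\|^2|v_t|^2\le r^2|v_t|^2.$$
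This is the only use of invertibility. It shows that the right side of (5.7) is bounded by a constant times the left side of (5.6). For $R$ and $n$ large we conclude that $\int\nu Q\lesssim\|Lv\|^2$.

*Step 5: limits.* We have $ds\,d\sigma=r^{-3}dx$, and $\psi\approx\tau$ for $s\le n$. So the last inequality gives
$$\tau\int_{r\le e^n}e^{2\Phi}r^{-\delta}\Big(|\nabla w|^2+\frac{\tau^2}{r^2}|w|^2\Big)dx\lesssim\int e^{2\Phi_n}r^2|P_Dw|^2dx.$$
By density this holds for compactly supported $w\in H^2$.

For general $w$, apply it to $\zeta(r/\rho)w$ and let $\rho\to\infty$ with $n$ fixed. The commutator contributes at most $C_{n,\tau,D}\int_{r\ge\rho}r^{1/4}(|w|^2+|\nabla w|^2)dx$, which tends to zero. Finally use $\Phi_n\le\Phi$ and $\delta\le\frac14$, and let $n\to\infty$. ∎

### 5.4. A solution that is static near infinity

Enlarge $R$ so that the obstacle, if there is one, lies in $\{r<R\}$.

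**Proposition 5.5.** *Some solution with data in $\mathcal K$ satisfies $u_t=0$ on $\mathbb R\times\{r>R+1\}$.*

*Proof.* For $\omega\in\mathcal K$, let $u^\omega$ be the solution with data $\omega$. By the Krylov–Bogolyubov theorem, the flow has an invariant Borel probability measure $\mu$ on $\mathcal K$. Let $\mathfrak H=L^2(\mathcal K,\mu;\mathbb C)$. Composition with the flow is a strongly continuous unitary group on $\mathfrak H$. By Stone's theorem it equals $e^{itD}$, with $D$ self-adjoint.

Define $\mathfrak H$-valued functions of $x$ by
$$\mathbf u(x)(\omega)=u^\omega(0,x),\qquad\mathbf w(x)(\omega)=u_t^\omega(0,x),\qquad\mathbf f(x)(\omega)=5k\,(u^\omega)^4u^\omega_t(0,x).$$
By Lemma 5.3, $\mathbf u\in H^2_{\rm loc}$, $\mathbf w\in H^1$ and $\mathbf f\in L^2$. The corresponding functions at time $t$ are obtained by applying $e^{itD}$.

In particular $\mathbf w=\lim_{t\to0}t^{-1}(e^{itD}-1)\mathbf u$ in $L^2_{\rm loc}$. So $\mathbf w(x)\perp\ker D$ for almost every $x$. With $\Pi_j=1_{[1/j,j]}(|D|)$, it follows that
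$$\Pi_j\mathbf w\to\mathbf w\ \text{ in }H^1,\qquad\Pi_j\mathbf w=iD\Pi_j\mathbf u.$$
Hence $\Pi_j\mathbf w\in H^2_{\rm loc}$. By Lemma 5.3(a), $r^{1/8}(|\Pi_j\mathbf w|+|\nabla\Pi_j\mathbf w|)\in L^2$. Differentiating the equation in time gives $P_D\Pi_j\mathbf w=\Pi_j\mathbf f$.

Let $\chi$ be smooth, with $\chi=0$ on $r\le R$ and $\chi=1$ on $r\ge R+1$. Apply Lemma 5.4 to $\chi\Pi_j\mathbf w$, in the Hilbert space $\Pi_j\mathfrak H$. The commutator $[P_D,\chi]\Pi_j\mathbf w$ is supported in $R\le r\le R+1$. It is bounded in $L^2$ uniformly in $j$, because Lemma 5.3(b) bounds both $\nabla\mathbf w$ and $D\mathbf w$. Put
$$I(\tau,a)=\int e^{2\Phi}r^{-a}\Big(|\nabla(\chi\mathbf w)|^2+\frac{\tau^2}{r^2}|\chi\mathbf w|^2\Big)dx.$$
The weight $\Phi$ is increasing in $r$. Letting $j\to\infty$ with Fatou's lemma gives
$$\tau I(\tau,\tfrac14)\lesssim\int e^{2\Phi}r^2|\chi\mathbf f|^2dx+e^{2\Phi(R+1)}.$$

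For each $\omega$, Hölder's inequality and Lemma 5.3(c) give
$$\|e^\Phi r\chi\,(u^\omega)^4u_t^\omega\|_2\lesssim\|e^\Phi r^{-1/4}\chi u_t^\omega\|_6.$$
Apply Sobolev's inequality, square, and integrate in $\omega$. For all $\tau\ge\frac14$ we obtain
$$\tau I(\tau,\tfrac14)\le C\,I(\tau,\tfrac12)+Ce^{2\Phi(R+1)},\tag{5.8}$$
with $C$ independent of $\tau$.

For fixed $\tau$ we have $e^\Phi\approx r^\tau$. Thus $I(\frac14,\frac12)<\infty$, since $\mathbf w\in H^1$. If $I(\tau,\frac12)<\infty$, then (5.8) gives $I(\tau,\frac14)<\infty$, which is equivalent to $I(\tau+\frac18,\frac12)<\infty$. By induction, these integrals are finite for all $\tau$.

For $\tau\ge2C$ we can therefore absorb the first term on the right of (5.8). This gives
$$\int_{r>R+1}r^{-9/4}|\mathbf w|^2dx\lesssim\tau^{-3}.$$
Letting $\tau\to\infty$ shows that $\mathbf w=0$ on $r>R+1$.

So the closed set $\{\omega:u_t^\omega(0)=0\text{ on }r>R+1\}$ has full measure, and contains $\operatorname{supp}\mu$. The support of $\mu$ is nonempty and invariant. Any of its points gives the required solution. ∎

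### 5.5. Analyticity and unique continuation

Let $u$ be the solution from Proposition 5.5. Put $\Omega'=\Omega\cap\{r<R+2\}$ and
$$\|f\|_*=\sum_{|J|\le2}\|\partial^Jf\|_{L^\infty(\mathbb R;L^2(\Omega'))}.$$
Since $H^2\subset L^\infty$ and $H^1\subset L^4$ on $\Omega'$, we have $\|f_1f_2\|_*\lesssim\|f_1\|_*\|f_2\|_*$. By Lemma 5.3, $\|u\|_*<\infty$.

Suppose $w$ is supported in $\{r\le R+1\}$, with $w[\cdot]\in L^\infty\mathcal H$ and $Pw,\partial_tPw\in L^\infty L^2$. Apply Lemma 5.2 to $w$ and to its difference quotients in time, and then use elliptic regularity. This gives
$$\|w\|_*\lesssim\|Pw\|_{L^\infty L^2}+\|\partial_tPw\|_{L^\infty L^2}.\tag{5.9}$$

Let $a_j=\|\partial_t^ju\|_*$, and suppose $a_0,\dots,a_j$ are finite. Then (5.9) applies to $w=\partial_t^{j+1}u$, for which $Pw=k\,\partial_t\partial_t^j(u^5)$. So, with $C$ independent of $j$,
$$a_{j+1}\le C\sum_{j_1+\dots+j_5=j}\frac{j!}{j_1!\cdots j_5!}\,a_{j_1}\cdots a_{j_5}.$$
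By induction $a_j\le y^{(j)}(0)$, where $y'=Cy^5$ and $y(0)=a_0$. Hence $a_j\le C_1^{j+1}j!$.

Thus $u$ extends holomorphically in $t$ to a strip, with values in $H^2(\Omega')$. The equation and interior elliptic regularity improve this, one derivative at a time, to values in $H^j_{\rm loc}(\Omega')$ for every $j$. So $u_t$ solves
$$(P-5ku^4)u_t=0,$$
whose coefficients are smooth in $\Omega'$ and holomorphic in $t$.

We use the following case of the theorem of Tataru, Robbiano–Zuily and Hörmander [T, RZ, H].

> Consider a second-order operator whose coefficients are smooth and extend holomorphically in $t$. Suppose its principal symbol is real, and definite on covectors with zero time component. Then a solution that vanishes on one side of a smooth non-characteristic hypersurface, near a point of it, vanishes in a neighbourhood of that point.

Let $O$ be the largest open subset of $\Omega$ such that $u_t=0$ on $\mathbb R\times O$. It contains $\{r>R+1\}$. Let $B\subset O$ be a ball with $\overline B\subset\Omega$. The cylinder $\mathbb R\times\partial B$ is non-characteristic, since $(g^{ij})>0$. So $u_t$ vanishes near $\{0\}\times\partial B$, and analyticity in time gives $\partial B\subset O$. Since $\Omega$ is connected, $O=\Omega$.

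Therefore $\partial_ig^{ij}\partial_ju=ku^5$. Testing with $u$ gives
$$\int\big(g^{ij}\partial_iu\partial_ju+ku^6\big)dx=0,$$
so $u=0$. The energy is constant on $\mathcal K$, so the original solution is zero as well. This proves Theorem 3, and completes the proofs of Theorem 1 and Corollary 4. ∎

## 6. Proof of Proposition 2

The set $\{\xi:p(x,\xi)\le1\}$ is an ellipsoid with $0$ in its interior. So $p$ is the dual norm of a Finsler metric comparable to the Euclidean one. The curves $\mathsf x(\cdot;x,\xi)$ are its unit-speed geodesics, and distinct $\xi\in\mathbb S^2$ give distinct geodesics.

Let $t>0$. By the Hopf–Rinow theorem, there is a minimising geodesic from $x$ of length greater than $t$. No other geodesic from $x$ meets it at time $t$, since that would produce a minimising curve with a corner. Hence $\Sigma(t,x,y)\ne\mathbb S^2$ for every $y$. For $t<0$ use the reversed Finsler metric. If $g$ is real-analytic, $\Sigma(t,x,y)$ is therefore a proper analytic subset of $\mathbb S^2$, and so a null set.

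Real-analytic metrics are dense, because $m+e^{s\Delta}(g-m)\to g$ in every seminorm of (1.4) as $s\downarrow0$.

Finally, the measure $|\Sigma(t,x,y)|$ is upper semicontinuous in $(g,t,x,y)$, by continuity of the flow. So for each $j\geq1$, the condition
$$|\Sigma(t,x,y)|<1/j\quad\text{whenever }|x|,|y|\le j\text{ and }1/j\le|t|\le j$$
defines an open set of metrics. The intersection of these sets is the set of non-refocusing metrics. ∎

## References

Theorem numbers refer to the arXiv versions.

[BG] H. Bahouri, P. Gérard, *High frequency approximation of solutions to critical nonlinear wave equations*, Amer. J. Math. 121 (1999).

[BS] H. Bahouri, J. Shatah, *Decay estimates for the critical semilinear wave equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 15 (1998).

[BSS] M. Blair, H. Smith, C. Sogge, *Strichartz estimates for the wave equation on manifolds with boundary*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

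[Bo] J. Bourgain, *Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case*, J. Amer. Math. Soc. 12 (1999).

[Bu] N. Burq, *Global Strichartz estimates for nontrapping geometries: about an article by H. Smith and C. Sogge*, Comm. PDE 28 (2003).

[BLP] N. Burq, G. Lebeau, F. Planchon, *Global existence for energy critical waves in 3-D domains*, J. Amer. Math. Soc. 21 (2008).

[DR] M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, XVIth International Congress on Mathematical Physics (2010).

[DL] B. Dodson, S. Looi, *Quantitative scattering for the energy-critical wave equation on asymptotically flat spacetimes*, arXiv:2509.12424.

[G1] P. Gérard, *Oscillations and concentration effects in semilinear dispersive wave equations*, J. Funct. Anal. 141 (1996).

[G2] P. Gérard, *Description du défaut de compacité de l'injection de Sobolev*, ESAIM Control Optim. Calc. Var. 3 (1998).

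[HR] J. Hale, G. Raugel, *Regularity, determining modes and Galerkin methods*, J. Math. Pures Appl. 82 (2003).

[H] L. Hörmander, *On the uniqueness of the Cauchy problem under partial analyticity assumptions*, in Geometrical Optics and Related Topics, Birkhäuser (1997).

[I] S. Ibrahim, *Geometric-optics for nonlinear concentrating waves in focusing and non-focusing two geometries*, Commun. Contemp. Math. 6 (2004).

[IM] S. Ibrahim, M. Majdoub, *Solutions globales de l'équation des ondes semi-linéaire critique à coefficients variables*, Bull. Soc. Math. France 131 (2003).

[JL] R. Joly, C. Laurent, *Stabilization for the semilinear wave equation with geometric control condition*, Anal. PDE 6 (2013).

[KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation*, Acta Math. 201 (2008).

[KT] H. Koch, D. Tataru, *Carleman estimates and absence of embedded eigenvalues*, Comm. Math. Phys. 267 (2006).

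[LL] D. Lafontaine, C. Laurent, *On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles*, arXiv:2604.15947.

[LLo] C. Laurent, C. Loyola, *Global propagation of analyticity and unique continuation for semilinear waves*, arXiv:2407.02866.

[LT] S.-Z. Looi, M. Tohaneanu, *Scattering for critical wave equations with variable coefficients*, arXiv:1912.06795.

[MST] J. Metcalfe, J. Sterbenz, D. Tataru, *Local energy decay for scalar fields on time dependent non-trapping backgrounds*, Amer. J. Math. 142 (2020); arXiv:1703.08064.

[MT] J. Metcalfe, D. Tataru, *Global parametrices and dispersive estimates for variable coefficient wave equations*, Math. Ann. 353 (2012); arXiv:0707.1191.

[RZ] L. Robbiano, C. Zuily, *Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients*, Invent. Math. 131 (1998).

[ShS] J. Shatah, M. Struwe, *Well-posedness in the energy space for semilinear wave equations with critical growth*, Int. Math. Res. Not. (1994).

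[SmS] H. Smith, C. Sogge, *Global Strichartz estimates for nontrapping perturbations of the Laplacian*, Comm. PDE 25 (2000).

[Tao] T. Tao, *Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions*, Dyn. Partial Differ. Equ. 3 (2006).

[T] D. Tataru, *Unique continuation for operators with partially analytic coefficients*, J. Math. Pures Appl. 78 (1999).

[ZL] Y. Zhou, N.-A. Lai, *Global existence of critical nonlinear wave equation with time dependent variable coefficients*, Comm. PDE 37 (2012).
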